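\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\NWM}{\operatorname{NWM}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}

\begin{document}

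\title[The Hausdorff dimension of non-weak mixing]{The Hausdorff dimension of non-weak mixing \\ for quadratic Veech surfaces \\ and exchanges of four intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Veech surface with quadratic trace field, for instance the unfolding of the regular pentagon. Avila and Delecroix proved that the directions in which the flow on $X$ is not weakly mixing form a set of Hausdorff dimension strictly between $0$ and $1$. We show that this dimension is the critical exponent of the series $\sum\|\ga\|^{-2t}\|\ga^\sigma\|^{-1}$, where $\ga$ runs through the Veech group and $\ga^\sigma$ is its Galois conjugate. For the pentagon it is at least $5/6$. By the same method, the non-weakly mixing interval exchanges with permutation $(4\,3\,2\,1)$ have codimension at most $1/6$. Chaika and Masur had asked whether the codimension of non-weak mixing is $1/2$ in all strata.
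\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper is about the exceptions to weak mixing among translation flows and interval exchanges. A measure preserving flow or map is \emph{weakly mixing} if it has no non-constant measurable eigenfunction. For a translation surface $X$ we put
$$
\NWM(X)=\{\theta : \text{the flow on $X$ in direction $\theta$ is not weakly mixing}\}.
$$
For an irreducible permutation $\pi$ of $d$ letters, $\NWM(\pi)$ is the set of length vectors, in the simplex of dimension $d-1$, whose interval exchange is not weakly mixing. Hausdorff dimension is denoted by $\HD$.

Avila and Forni \cite{AF} proved that weak mixing is typical in genus at least two. Their theorem says nothing about an individual surface, such as the unfolding of a regular polygon. These unfoldings are \emph{Veech surfaces} \cite{V89,V92}: the derivatives of their affine automorphisms form a lattice in $\SL_2(\R)$, the \emph{Veech group}. The traces of this group generate a number field $K$, the \emph{trace field}. The following is proved in \cite{AD}.

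\begin{thm}[Avila and Delecroix]\label{AD theo}
If $X$ is a Veech surface with $K\neq\Q$, then $\HD(\NWM(X))<1$. If $K$ is quadratic, then $\HD(\NWM(X))>0$.
\end{thm}

We find the value of this dimension whenever $K$ is quadratic. After a linear change of $X$, its periods lie in $K^2$ and its Veech group $\Gamma$ lies in $\SL_2(K)$, see \cite{KS}. Let $\ga^\sigma$ be the matrix obtained by applying the non-trivial automorphism $\sigma$ of $K$ to the entries of $\ga$, and consider
\begin{equation}\label{series}
\sum_{\ga\in\Gamma}\frac{1}{\|\ga\|^{2t}\,\|\ga^\sigma\|}.
\end{equation}

\begin{dfn}
We write $\delta$ for the abscissa of convergence of \eqref{series} and call it the critical exponent of $X$.
\end{dfn}

This number does not depend on the normalization of $X$, and it does not change when $\Gamma$ is replaced by a subgroup of finite index. Let $\chi\in[0,1)$ be the Lyapunov exponent of the representation $\ga\mapsto\ga^\sigma$, recalled in Section \ref{s2}.

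\begin{thm}\label{theo main}
For every Veech surface $X$ with quadratic trace field,
$$
\HD(\NWM(X))=\delta\geq 1-\frac\chi2 .
$$
The directions with a non-constant continuous eigenfunction also form a set of dimension $\delta$.
\end{thm}

The exponent $\chi$ is known in many cases, and this gives explicit bounds.

\begin{cor}\label{cor main}
The non-weakly mixing directions have dimension at least $5/6$ for the billiards in the regular pentagon and octagon, and at least $3/4$ for the regular decagon.
\end{cor}

For interval exchanges, Avila and Leguil \cite{AL} showed that $\NWM(\pi)$ has positive codimension unless $\pi$ is a rotation. Lower bounds for its dimension have come from non-ergodic exchanges. These have codimension $1/2$ for the permutations $(d\,\dots\,2\,1)$, $d\ge4$, by Athreya and Chaika \cite{AC} and Chaika and Masur \cite{CM}; see Wei \cite{Wei} for recent work on other strata. By Masur's bound \cite{Ma}, non-ergodicity cannot give more. For odd $d$, the results of \cite{BN} and \cite{AAEKMU} show that $\NWM(d\,\dots\,2\,1)$ has codimension exactly $1/2$. In the introduction of \cite{CM}, Chaika and Masur ask for the dimension of $\NWM(\pi)$, and whether the value $1/2$ is uniform in all strata. It is not, and it fails already for four intervals, where the known lower bound for the dimension was $5/2$.

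\begin{thm}\label{theo iet}
If $\pi$ is in the Rauzy class of $(4\,3\,2\,1)$, then
$$
\HD(\NWM(\pi))\geq\frac{17}6 .
$$
This bound holds even for the set of those $\lambda$ for which the exchange is uniquely ergodic and has the eigenvalue $e^{2\pi i\lambda_1}$.
\end{thm}

We do not determine the exact dimension in Theorem \ref{theo iet}, and we do not treat trace fields of degree three or more.

\smallskip

The lower bounds resemble an argument of Mayer and Urba\'nski \cite{MU}, who identified the dimension of the escaping set of certain meromorphic functions with a critical exponent. Below that exponent their series diverges, so finite pieces of it are large enough to pay for any fixed detour. They compose each inverse branch with detours that force escape, and use the resulting maps as generators of a non-autonomous iterated function system. In our problem it is the Galois conjugate orbit that has to escape, and the detours are maps that shrink a given cohomology class. The use of elements with elliptic conjugate for this purpose is taken from \cite{AD}.

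Section \ref{s2} fixes notation. Section \ref{s3} contains the upper bound. It rests on a count of pairs of elements whose conjugates are close, in the spirit of Kesten's work on return probabilities \cite{Ke}. The same count shows that elements with bounded conjugate already account for the whole exponent $\delta$. Section \ref{s4} records what we need about non-autonomous systems, and Section \ref{s5} builds one from these elements and completes the proof of Theorem \ref{theo main}. In Section \ref{s6} we carry out the pairing along horocycles in the stratum $\cH(2)$ and prove Theorem \ref{theo iet}. Section \ref{s7} treats the polygons of Corollary \ref{cor main}.

\section{Preliminaries}\label{s2}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\asymp B$ if also $B\lesssim A$. The Euclidean norm of a vector is $|\cdot|$ and the operator norm is $\|\cdot\|$. Directions are points of the projective line $\PP$. The rotation $r_\theta$ sends the first basis vector to a unit vector $e_\theta$ of direction $\theta$, and
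$$
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
\bar u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.
$$
The action of $g\in\SL_2(\R)$ on $\PP$ has derivative $|Dg(\theta)|=|ge_\theta|^{-2}$.

Let $\HH=\SL_2(\R)/\mathrm{SO}(2)$ be the hyperbolic plane, with base point $o$. Put $\ell(g)=d(o,go)=2\log\|g\|$. The geodesic ray from $o$ to $\theta\in\PP=\partial\HH$ is $z_\theta(t)=r_\theta g_{t/2}o$. Thus
\begin{equation}\label{frame}
d(go,z_\theta(t))\le D\quad\Longrightarrow\quad g=r_\theta g_{t/2}b\ \text{ with }\ \|b\|\le e^{D/2}.
\end{equation}
We fix a partition of $\HH$ into \emph{cells} of diameter at most $1$, each containing a disk of radius $1/4$. A disk of radius $R$ meets $\lesssim e^R$ cells.

Until the end of Section \ref{s5}, $X$ is as in Theorem \ref{theo main} and $\Gamma$ is a torsion-free subgroup of finite index in its group of orientation preserving affine automorphisms. The derivative embeds $\Gamma$ in $\SL_2(K)$, and $\Gamma$ acts freely on $\HH$. We use the same letter for an automorphism, its derivative and its action on homology. The holonomy map $\hol:H_1(X,\Q)\to K^2$ and its conjugate extend linearly to $H_1(X,\R)$ and satisfy
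$$
\hol(\ga c)=\ga\hol(c),\qquad \hol^\sigma(\ga c)=\ga^\sigma\hol^\sigma(c).
$$
The traces of $\Gamma$ still generate $K$ \cite{KS}, so the irreducible representations $\ga$ and $\ga^\sigma$ are not isomorphic.

We shall use Veech's dichotomy \cite{V89}. If $\theta$ is one of the countably many cusps of $\Gamma$, then $X$ is a union of cylinders of direction $\theta$, and $\Gamma$ contains a parabolic \emph{multitwist}, that is, a product of powers of the Dehn twists in these cylinders. In every other direction the flow is uniquely ergodic.

Fix a $\Gamma$-invariant family of disjoint closed horoballs, one at each cusp and none containing $o$. Their complement is within bounded distance of $\Gamma o$.

\begin{lem}\label{map f}
There is a Lipschitz map $f:\HH\to\HH$ that is isometric on each horoball and satisfies $f(\ga z)=\ga^\sigma f(z)$ for $\ga\in\Gamma$.
\end{lem}

\begin{proof}
The stabilizer of a horoball is generated by a parabolic $\ga$. Then $\ga^\sigma$ is parabolic too, so some isometry of $\HH$, possibly orientation reversing, conjugates $\ga$ to $\ga^\sigma$. This defines $f$ equivariantly on the horoballs. Equivariant maps are sections of a bundle over $\Gamma\backslash\HH$ with contractible fibre, so $f$ has a smooth equivariant extension. Its derivative is bounded because the remaining part of $\Gamma\backslash\HH$ is relatively compact.
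\end{proof}

In particular $d(f(\ga o),\ga^\sigma o)$ is constant and $\ell(\ga^\sigma)\lesssim1+\ell(\ga)$.

Finally, $\chi$ is the non-negative Lyapunov exponent of the Kontsevich--Zorich cocycle on the plane spanned by the coordinates of $\hol^\sigma$. For almost every $\theta$ we thus have $\ell(\ga^\sigma)/\ell(\ga)\to\chi$ when $\ga o$ tends to infinity within bounded distance of the ray $z_\theta$. By Forni's theorem \cite{Fo}, $\chi<1$.

\section{Estimates and upper bound}\label{s3}

\subsection{Counting estimates}
Let $\delta_0$ be the abscissa of convergence of
\begin{equation}\label{series0}
\sum_{\ga\in\Gamma,\ \|\ga^\sigma\|\le2}e^{-t\ell(\ga)}.
\end{equation}

\begin{lem}\label{pairs}
Let $s>\max\{\delta_0,1/2\}$. If $E$ is a union of $N$ cells and $R\ge0$, then
$$
\#\{\ga\in\Gamma:\ell(\ga)\le R,\ \ga^\sigma o\in E\}\lesssim e^{sR}\sqrt N .
$$
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality it is enough to show that there are $\lesssim e^{2sR}$ pairs $(\ga_1,\ga_2)$ with $\ell(\ga_i)\le R$ and with $\ga_1^\sigma o$, $\ga_2^\sigma o$ in the same cell. For such a pair, $g=\ga_1^{-1}\ga_2$ satisfies $\|g^\sigma\|\le e^{1/2}\le 2$ and $\ell(g)\le2R$.

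Given $g$, the point $z=\ga_1^{-1}o$ is within $R$ of both $o$ and $go$. If $m$ is the midpoint of $[o,go]$, the formula for the median of a triangle gives
$$
\cosh d(z,m)\,\cosh(\ell(g)/2)\le\cosh R .
$$
The orbit $\Gamma o$ is uniformly separated, so there are $\lesssim e^{R-\ell(g)/2}$ choices for $\ga_1$. Since $s>1/2$ and $\ell(g)\le2R$, this is at most a constant times $e^{2sR}e^{-s\ell(g)}$. Now sum over $g$, using $s>\delta_0$.
\end{proof}

\begin{lem}\label{exponents}
We have $\delta_0=\delta\ge1-\chi/2>1/2$.
\end{lem}

\begin{proof}
Large circles equidistribute in $\Gamma\backslash\HH$ \cite{EM}. So there is $D$ such that, for $\eps>0$ and all large $R$, at least half of the directions $\theta$ admit $\ga\in\Gamma$ with $d(\ga o,z_\theta(R))\le D$ and $\ell(\ga^\sigma)\le(\chi+\eps)R$. One $\ga$ serves a set of directions of measure $\lesssim e^{-R}$. These elements therefore contribute $\gtrsim e^{(1-t-(\chi+\eps)/2)R}$ to \eqref{series}, and $\delta\ge1-\chi/2$.

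Clearly $\delta_0\le\delta$. Let $s>\max\{\delta_0,1/2\}$. Grouping elements according to the integer part $r$ of $\ell(\ga^\sigma)$, we get from Lemma \ref{pairs}, for $R\ge1$,
$$
\sum_{\ell(\ga)\le R}\|\ga^\sigma\|^{-1}\lesssim\sum_{0\le r\le CR}e^{-r/2}e^{sR}e^{r/2}\lesssim Re^{sR}.
$$
Hence $\delta\le\max\{\delta_0,1/2\}$. As $\delta>1/2$, this gives $\delta\le\delta_0$.
\end{proof}

\subsection{Eigenvalues force escape}
The next proposition is a form of Veech's criterion \cite{V84}. In substance it is due to Avila and Delecroix \cite{AD}. We prove the version we need.

\begin{prop}\label{criterion}
Let $\theta\in\NWM(X)$ not be a cusp. Then there are a row vector $v\in K^2\setminus\{0\}$, times $t_k\to\infty$ and elements $\ga_k\in\Gamma$ such that $d(\ga_ko,z_\theta(t_k))$ is bounded and $v\ga_k^\sigma\to0$.
\end{prop}

\begin{proof}
The flow $\phi_t$ in direction $e_\theta$ is ergodic. So there are $\nu\ne0$ and $F$ with $|F|=1$ and $F\circ\phi_t=e^{2\pi i\nu t}F$. Let $\psi_s$ be the perpendicular flow. Then
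$$
\omega(r):=\sup_{|s|\le r}\|F\circ\psi_s-F\|_{L^1}\longrightarrow0\quad\text{as } r\to0 .
$$
Write $\eta(c)$ and $\xi(c)$ for the components of $\hol(c)$ along $\phi$ and $\psi$.

\emph{Step 1: one cylinder.} Let $c$ be the core of a cylinder of area $A$, with $\eta=\eta(c)$ and $\xi=\xi(c)$ non-zero. Let $R_\tau$ rotate this cylinder by $\tau$ full turns. For $|\tau\xi\eta|\le A/3$ we have $R_\tau=\psi_{\tau\xi}\circ\phi_{\tau\eta}$ on the open middle third $U$ of the cylinder, whence
$$
\|F\circ R_\tau-e^{2\pi i\nu\tau\eta}F\|_{L^1(U)}\le\omega(A/|\eta|).
$$
The maps $R_\tau$ preserve $U$ and its measure, and $R_j$ is the identity for integer $j$. Iterating the last inequality, we obtain
\begin{equation}\label{cyl}
\dist(j\nu\eta(c),\Z)\le C_A\big(1+j|\xi(c)\eta(c)|\big)\,\omega(A/|\eta(c)|),\qquad j\ge1 .
\end{equation}

\emph{Step 2: integer approximations.} The ray $z_\theta$ leaves every horoball it enters. Choose $t_k\uparrow\infty$ and $\ga_k$ with $d(\ga_ko,z_\theta(t_k))$ bounded, in such a way that either $t_{k+1}-t_k\le1$, or $t_k$ and $t_{k+1}$ are the times of entry into and exit from one horoball. Then
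$$
\ga_{k+1}=\ga_kP_k^{a_k}b_k,\qquad 1+a_k\asymp e^{(t_{k+1}-t_k)/2},
$$
where $a_k\ge0$, the $P_k$ belong to a finite set of multitwists, and the $b_k$ to a finite subset of $\Gamma$.

Let $\cL\subset H_1(X,\Z)$ be the $\Gamma$-invariant subgroup generated by all cores of cylinders. Let $\cC$ be a finite set of cores that generates $\cL$ and contains the cores of all the $P_k$. By \eqref{frame}, for $c\in\cC$,
$$
|\eta(\ga_kc)|\lesssim e^{t_k/2},\qquad|\xi(\ga_kc)|\lesssim e^{-t_k/2}.
$$
There are finitely many cylinders of bounded circumference and none has direction $\theta$, so $|\eta(\ga_kc)|\to\infty$. Affine automorphisms preserve area, and \eqref{cyl} gives $\dist(\nu\eta(\ga_kc),\Z)\to0$. For large $k$ the nearest integers satisfy a finite generating set of the relations among the elements of $\cC$. They define a homomorphism $n_k:\cL\to\Z$, and $\alpha_k=\nu\eta-n_k$ satisfies $\alpha_k\circ\ga_k\to0$ on $\cL$.

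\emph{Step 3: the sequence $n_k$ is eventually constant.} If $c$ is a core of $P_k$, then $\ga_kc=\ga_{k+1}b_k^{-1}c$. Hence $|\xi(\ga_kc)|\lesssim e^{-t_{k+1}/2}$ and $|\xi(\ga_kc)\eta(\ga_kc)|\lesssim1/(1+a_k)$. By \eqref{cyl}, the distance from $j\alpha_k(\ga_kc)$ to $\Z$ tends to zero uniformly in $1\le j\le1+a_k$. A progression with small steps cannot pass from one integer to the next while staying close to $\Z$, so $a_k\alpha_k(\ga_kc)\to0$.

For $c'\in\cL$, the class $P_k^{a_k}c'-c'$ equals $a_k(P_kc'-c')$, and $P_kc'-c'$ is a combination of the cores of $P_k$. It follows that $\alpha_k\circ\ga_{k+1}\to0$. So the integer valued homomorphism $(n_{k+1}-n_k)\circ\ga_{k+1}$ tends to zero, and $n_k=n$ for all large $k$. We have shown that
\begin{equation}\label{stable}
(\nu\eta-n)\circ\ga_k\to0\quad\text{on }\cL\otimes\R .
\end{equation}

\emph{Step 4: conjugation.} Define $\iota:\R^2\to H_1(X,\R)$ by requiring that the intersection number $\iota(x)\cdot c$ be $\det(x,\hol c)$ for all $c$. This map is defined over $K$, and $\ga\iota(x)=\iota(\ga x)$, $\ga\iota^\sigma(x)=\iota^\sigma(\ga^\sigma x)$. If $x$ points to a cusp, then $\iota(x)$ is a combination of the cores in that direction. So the image of $\iota$, and hence that of $\iota^\sigma$, lies in $\cL\otimes\R$. Up to sign, $\hol\circ\,\iota$ is multiplication by the area of $X$. The map $\hol\circ\,\iota^\sigma$ intertwines two non-isomorphic irreducible representations, so it vanishes.

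Put $v=n\circ\iota^\sigma$. Composing \eqref{stable} with $\iota^\sigma$ gives $v\ga_k^\sigma\to0$. If $v$ were zero, so would be its conjugate $n\circ\iota$. Composing \eqref{stable} with $\iota$ would then give $e_\theta^{T}\ga_k\to0$, in contradiction with \eqref{frame}.
\end{proof}

\subsection{Upper estimate}
For a row vector $v\neq0$ define $Y_v$ on $\HH$ by $Y_v(go)=|vg|^{-2}$, and put
$$
\cI_v=\Big\{\theta:\limsup_{t\to\infty}Y_v\big(f(z_\theta(t))\big)=\infty\Big\}.
$$

\begin{prop}\label{prop upper}
For every $v\neq 0$ we have $\HD(\cI_v)\le\delta$. Consequently $\HD(\NWM(X))\le\delta$.
\end{prop}

\begin{proof}
By Proposition \ref{criterion}, $\NWM(X)$ is covered by the cusps and countably many sets $\cI_v$. So it suffices to prove the first claim. Fix $s>\delta$. By Lemma \ref{exponents}, $s>1/2$ and Lemma \ref{pairs} applies.

Identify the target of $f$ with the upper half-plane so that $Y_v=\operatorname{Im}$, and let $w_0=f(o)$. If $\theta\in\cI_v$, there are arbitrarily large $t$ at which $\operatorname{Im}f(z_\theta(\cdot))$ attains its maximum over $[0,t]$. Let $m=\lceil t\rceil$. Since $f$ is Lipschitz, $w=f(z_\theta(t))$ satisfies
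$$
\operatorname{Im}w_0\le\operatorname{Im}w\le e^{Cm}\operatorname{Im}w_0,\qquad|w-w_0|\le Cm\operatorname{Im}w .
$$
These inequalities confine $w$ to a union $E_m$ of $\lesssim m^2$ cells. So the ray $z_\theta$ meets infinitely many of the sets
$$
F_m=\{z\in\HH:m-1\le d(o,z)\le m,\ f(z)\in E_m\}.
$$

We claim that $F_m$ is covered by $\lesssim m^4e^{sm}$ unit disks. For the part of $F_m$ outside the horoballs this follows directly from Lemma \ref{pairs}. Let $B$ be a horoball containing a point $z\in F_m$. Choose $\ga$ with $\ga o$ at bounded distance from the point of $B$ nearest to $o$, and let $k=\lceil\ell(\ga)\rceil$. Each $\ga$ is chosen for boundedly many horoballs. As $B$ is convex,
$$
d(o,z)\ge k+d(\ga o,z)-C .
$$
Hence $k\le m+C$ and, $f$ being isometric on $B$, the point $\ga^\sigma o$ is within $m-k+C'$ of $E_m$. It therefore lies in a fixed union of $\lesssim m^2e^{m-k}$ cells. By Lemma \ref{pairs}, the number of horoballs with a given $k$ is
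$$
\lesssim e^{sk}\,m\,e^{(m-k)/2}\lesssim me^{sm}.
$$
Using again that $f$ is isometric on $B$, we cover $F_m\cap B$ by $\lesssim m^2$ unit disks. Summing over $k$ proves the claim.

A unit disk meeting $F_m$ is seen from $o$ under an angle $\lesssim e^{-m}$. Since $\sum m^4e^{sm}e^{-s'm}<\infty$ for $s'>s$, we get $\HD(\cI_v)\le s$.
\end{proof}

\section{Non-autonomous IFS}\label{s4}

In a non-autonomous iterated function system \cite{RU}, the family of maps changes from one step to the next. In our systems it also depends on the maps chosen before. We estimate their limit sets with the mass distribution principle, in the following form.

\begin{lem}\label{mass}
Let $Z$ be a random point that always lies in a set $\Lambda$, and let $c>0$ and $\rho,q\in(0,1)$. Suppose that $\Prob(Z\in B)\le q^j$ for all $j\ge1$ and all closed sets $B$ of diameter less than $c\rho^j$. Then $\HD(\Lambda)\ge\log q/\log\rho$.
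\end{lem}

Let $J$ be a compact interval and $N\ge2$. Suppose that a $C^1$ map $\Phi_{i_1\dots i_k}:J\to J$ is given for each non-empty word in the letters $1,\dots,N$. The \emph{limit set} consists of the points
$$
\bigcap_{k\ge1}\Phi_{i_1}\circ\Phi_{i_1i_2}\circ\dots\circ\Phi_{i_1\dots i_k}(J).
$$

\begin{lem}\label{ifs}
Assume that $0<\rho\le|D\Phi|\le1/2$ for all these maps. Assume also that the images of $J$ under two maps whose words differ only in the last letter are at distance at least $\rho$. Then the limit set has dimension at least $\log N/\log(1/\rho)$.
\end{lem}

\begin{proof}
Points whose codes differ within the first $j$ letters are at distance at least $\rho^j$. Choose the letters independently and uniformly, and apply Lemma \ref{mass} with $q=1/N$.
\end{proof}

\section{Lower bound}\label{s5}

\subsection{Eigenfunctions}
Fix a non-zero row vector $v\in K^2$. The cohomology class $n=v^\sigma\hol+v\hol^\sigma$ is rational. After multiplying $v$ by an integer we may assume that it is integral.

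\begin{lem}\label{eigen}
Let $\ga_k=W_1\cdots W_k$, where the $W_k$ belong to a finite subset of $\Gamma$. Suppose that $|\ga_k^{-1}e_\theta|\le1$ for all $k$ and that $\sum_k|v\ga_k^\sigma|<\infty$. Then the flow in direction $e_\theta$ has a continuous eigenfunction of frequency $v^\sigma e_\theta$.
\end{lem}

\begin{proof}
Choose, linearly in $c\in H^1(X,\R)$, a smooth closed form $\beta(c)$ that represents $c$ and vanishes near the cone points. Let $\ga_0$ be the identity, and put
$$
c_k=v\ga_k^\sigma\hol^\sigma=\ga_k^*c_0,\qquad\beta_k=(\ga_k^{-1})^*\beta(c_k).
$$
All the $\beta_k$ represent $c_0$. The exact form
$$
\ga_k^*(\beta_{k+1}-\beta_k)=(W_{k+1}^{-1})^*\beta(W_{k+1}^*c_k)-\beta(c_k)
$$
is the image of $c_k$ under one of finitely many linear maps. Hence $\beta_{k+1}-\beta_k=dU_k$ with $\sup|U_k|\lesssim|v\ga_k^\sigma|$, and $U=\sum U_k$ is continuous.

Let $I$ be a segment in direction $e_\theta$ from $x$ to $y$. The segment $\ga_k^{-1}I$ is not longer than $I$, so $\int_I\beta_k\to0$. Thus $\int_I\beta_0+U(y)-U(x)=0$. Let $\alpha$ be the form with constant coefficients that represents $v^\sigma\hol$. Since $\alpha+\beta_0$ has integer periods,
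$$
F(x)=\exp2\pi i\Big(U(x)+\int_{x_0}^x(\alpha+\beta_0)\Big)
$$
is well defined and continuous, and $F(y)=\exp(2\pi i\int_I\alpha)F(x)$.
\end{proof}

\subsection{The generators}
As $\delta_0>0$, the group $\Gamma^\sigma$ is not discrete. It is Zariski dense, so the Lie algebra of its closure is a non-zero ideal. Hence $\Gamma^\sigma$ is dense in $\SL_2(\R)$. In particular $p^\sigma$ is elliptic for some $p\in\Gamma$. This $p$ is neither parabolic nor of finite order, so it is hyperbolic. Let $p^+$ and $p^-$ be its attracting and repelling fixed points. Fix a compact interval $J\subset\PP\setminus\{p^-\}$ with $p^+$ in its interior.

We first construct the detours.

\begin{lem}\label{detour}
For every $\eps>0$ there is a finite set $\cS\subset\Gamma$ of elements mapping $J$ into $J$ such that every row vector $x$ satisfies $|xS^\sigma|\le\eps|x|$ for some $S\in\cS$.
\end{lem}

\begin{proof}
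Let $C=\sup_k\|(p^\sigma)^k\|<\infty$. By density of $\Gamma^\sigma$ and compactness of the unit circle, there are $m_1,\dots,m_r\in\Gamma$ such that each $x$ satisfies $|xm_i^\sigma|\le\eps C^{-2}|x|$ for some $i$.

We have $m_ip^+\ne p^-$. Otherwise $m_ipm_i^{-1}$ and $p$ would share one fixed point, hence both by discreteness, and $m_i$ would reverse the axis of $p$ and fix a point of it. So $S_i=p^km_ip^k$ maps $J$ into $J$ for all $i$ once $k$ is large. These elements form the required set.
\end{proof}

The divergence of \eqref{series0} supplies the other generators.

\begin{lem}\label{blocks}
There is $C_0$ with the following property. For each $s\in(0,\delta)$ there are arbitrarily large $R$ and elements $G_1,\dots,G_N\in\Gamma$, with $N\ge e^{sR}/C_0$, such that
\begin{enumerate}
\item $\|G_i^\sigma\|\le C_0$;
\item $e^{-R}/C_0\le|DG_i|\le C_0e^{-R}$ on $J$;
\item the intervals $G_iJ$ lie in $J$, at mutual distance at least $e^{-R}$.
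\end{enumerate}
\end{lem}

\begin{proof}
The action of $\Gamma$ on $\PP$ is minimal. By compactness there are $r>0$ and a finite set $\mathcal F\subset\Gamma$ such that, for each $\zeta\in\PP$, some $a\in\mathcal F$ maps the $r$-neighborhood of $\zeta$ into $J$, and some $b\in\mathcal F$ satisfies $\dist(bJ,\zeta)\ge r$.

Since $s<\delta_0$, for arbitrarily large $R$ there are at least $e^{sR}$ elements $g$ with $\|g^\sigma\|\le2$ and $R\le\ell(g)\le R+1$. Let $g^-$ be the direction most contracted by the matrix $g$, and $g^+$ the endpoint of the ray from $o$ through $go$. Outside the $r$-neighborhood of $g^-$, the map $g$ has derivative $\asymp e^{-R}$ and takes values within $O(e^{-R})$ of $g^+$. Choose $a$ for $\zeta=g^+$ and $b$ for $\zeta=g^-$. Then $G=agb$ maps $J$ into $J$ and satisfies (1) and (2).

Keep the elements $g$ with the most frequent pair $(a,b)$. Those for which $g^+$ lies in a given arc of length $O(e^{-R})$ have $go$ in a disk of bounded radius, so their number is bounded. A definite proportion of the $G$ therefore satisfies (3).
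\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{theo main}}
In view of Lemma \ref{exponents} and Proposition \ref{prop upper}, only the following remains.

\begin{prop}
The directions with a non-constant continuous eigenfunction form a set of dimension at least $\delta$.
\end{prop}

\begin{proof}
Take $\cS$ from Lemma \ref{detour} with $\eps=1/(2C_0)$. Then take $s<\delta$, a large $R$, and $G_1,\dots,G_N$ as in Lemma \ref{blocks}. Suppose that $W_1,\dots,W_k$ have been chosen, with product $\ga_k$. Pick $S\in\cS$ for the vector $x=v\ga_k^\sigma$, and let the $N$ choices for $W_{k+1}$ be
$$
SG_1,\ \dots,\ SG_N .
$$
Along every branch of this system, $|v\ga_k^\sigma|\le2^{-k}|v|$.

The set $\cS$ does not depend on $R$. So Lemma \ref{ifs} applies with $\rho=e^{-R}/C$, where $C$ is independent of $R$, and the limit set has dimension at least
$$
\frac{sR-\log C_0}{R+\log C}.
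$$
If $\theta$ is the limit point of a branch, then $\ga_k^{-1}\theta\in J$ and $|\ga_k^{-1}e_\theta|^2=|D\ga_k(\ga_k^{-1}\theta)|\le1$. Lemma \ref{eigen} gives an eigenfunction, whose frequency $v^\sigma e_\theta$ vanishes for only one direction. Let $R\to\infty$ and then $s\to\delta$.
\end{proof}

\section{Exchanges of four intervals}\label{s6}

We now replace the Veech group by the semigroup of loops of Rauzy induction. The role of $\|\ga^\sigma\|$ is played by the second singular value $s_2(M)$ of a matrix $M$. The resulting system is not conformal, so besides counting its generators we have to know how they are spread out.

\subsection{Rauzy induction}
The facts recalled here are in \cite{V82} and \cite{Yo}. Let $\Delta$ be the closed simplex of non-negative vectors in $\R^4$ with sum one. The projective action on $\Delta$ of a non-negative invertible matrix is written $M\cdot\lambda$.

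A step of Rauzy induction has type $\mathsf t$ or $\mathsf b$ according to whether the last interval of the top or of the bottom row is the longer one. The matrix of a path in the Rauzy diagram is obtained from the identity by adding, at each step, the column of the longer interval to that of the shorter. We use the same letter for a path and its matrix. The induction of $\lambda$ starts with $M$ exactly when $\lambda$ is interior to $M\cdot\Delta$. In that case, if a function equals $v_i$ on the $i$-th interval, its sums along the first returns to the inducing interval are the entries of $M^Tv$. The volume of $M\cdot\Delta$ is inversely proportional to the product of the column sums of $M$.

By a \emph{loop} we mean a loop at $(4\,3\,2\,1)$. All loops preserve one symplectic form on $\R^4$, so
\begin{equation}\label{sympl}
\|M^{-1}\|\asymp\|M\|,\qquad s_2(M^{-1})\asymp s_2(M).
\end{equation}
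The loops $\mathsf{tbbtt\,ttbt\,bbb}$ and $\mathsf{ttbt\,bbtb}$ have the matrices
$$
A=\begin{pmatrix}1&1&1&1\\1&4&6&4\\0&0&2&1\\2&4&5&4\end{pmatrix},\qquad
B=\begin{pmatrix}1&1&1&1\\1&2&0&0\\0&0&2&1\\2&3&2&2\end{pmatrix}.
$$
Both have positive squares, and we put $M_*=B^2$. Their characteristic polynomials are $x^4-11x^3+18x^2-11x+1$ and $x^4-7x^3+13x^2-7x+1$. On the eigenvalues, $x+1/x$ takes the values $(11\pm\sqrt{57})/2$ for $A$ and $(7\pm\sqrt5)/2$ for $B$. So $B$ has a two-dimensional stable space. The matrix $A$ has two eigenvalues on the unit circle. They are not roots of unity, being Galois conjugate to the leading eigenvalue.

Let $\cH$ be the space of area one surfaces in the stratum $\cH(2)$ with a marked outgoing horizontal separatrix. The universal cover of $\SL_2(\R)$ acts on $\cH$ and preserves the Masur--Veech probability measure $\mu$. The flow $g_t$ is ergodic. Suspension data $(\lambda,\tau)$ over $(4\,3\,2\,1)$, of area one, are local period coordinates on $\cH$. If a point of $\cH$ without horizontal or vertical saddle connections is given by two such data, then the one with the shorter base is obtained from the other by Rauzy induction.

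For $x\in\cH$, let $N(x)\subset H^1(x,\R)$ be the symplectic complement of the plane spanned by the real and imaginary parts of the differential. This plane is constant along orbits of the group. Let $\|g\|_x$ be the norm of the identity of $N(x)$, from the Hodge norm of $x$ to that of $gx$. These Hodge norms are compatible with the symplectic form, so they are points of a hyperbolic plane, at distance $2\log\|g\|_x$. Forni's inequality \cite{Fo} gives $\|g\|_x\le\|g\|$. By Bainbridge's theorem \cite{Ba},
\begin{equation}\label{third}
\lim_{t\to\infty}\frac1t\log\|g_t\|_x=\frac13\qquad\text{for $\mu$-almost every $x$.}
\end{equation}

\subsection{Loops with bounded second singular value}

\begin{lem}\label{neutral}
There is $C_0$ with the following property. For each $\eps\in(0,1/20)$ there are arbitrarily large $L$ and a random loop $M$, taking finitely many values, such that
\begin{enumerate}
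\item $M$ starts and ends with $M_*$, all its entries lie in $[L/C_0,C_0L]$, and $s_2(M)\le C_0$;
\item each value of $M$ has probability at most $C_0L^{-11/3+4\eps}$;
\item for every line, the probability that $M\cdot\Delta$ comes within $1/L$ of that line is at most $C_0L^{-2+\eps}$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a small ball $\cB\subset\cH$ in the coordinates $(\lambda,\tau)$, relatively compact in the chart, on which both the next and the previous steps of the invertible induction form the loop $M_*$. Let $\cB_0$ be a smaller concentric ball. For $z\in\cB$ let $\lambda(z)\in\Delta$ be its normalized length vector. The image of $\mu|_\cB$ under this map has bounded density.

A direct computation gives, for $S>0$,
\begin{equation}\label{bruhat}
g_{\log S}\,u_{-1/S}\,w=\bar u_{-1/S}\,u_S,\qquad w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}
By continuity in $S$, this also holds in the universal cover for one fixed lift of $w$. By ergodicity there is $a>0$ such that $\cG=w^{-1}\cB_0\cap g_{-a}\cB_0$ has positive measure. For $x\in\cG$ put
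$$
E(x)=\{S>0:u_Sx\in\cG,\ \|u_S\|_x\le2\}.
$$

\emph{Step 1: pairing.} Let $Q=e^{2T}$ be large. For $y\in\cH$ and $s\in[0,1]$ let $x_s=g_Tu_sy=u_{sQ}g_Ty$, and let $I(y)$ be the set of $s$ such that $x_s\in\cG$ and $\|g_Tu_s\|_y\le e^{(1/3+\eps)T}$. By invariance of $\mu$ and \eqref{third}, the mean length of $I(y)$ tends to $\mu(\cG)$ as $T\to\infty$.

Divide $I(y)$ into classes according to the cell that contains the Hodge norm of $x_s$ on $N(y)$. There are $\lesssim Q^{1/3+\eps}$ classes. If $s<s'$ are in the same class, then $(s'-s)Q\in E(x_s)$. Discard those $s$ for which the part of their class to the right of $s$ has measure less than $Q^{-1/3-2\eps}$. This removes measure at most $Q^{-1/3-2\eps}$ from each class, hence $\lesssim Q^{-\eps}$ in all. Each $x_s$ has distribution $\mu$ when $y$ does. So the points $x\in\cG$ with
$$
|E(x)\cap[0,Q]|\ge Q^{2/3-2\eps}
$$
have measure at least $\mu(\cG)/2$.

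The interval $[0,Q^{1/2}]$ is negligible here, and $[Q^{1/2},Q]$ is covered by at most $\log Q$ intervals $[L,2L]$. Hence there are $L\in[Q^{1/2},Q]$ and $\cG_1\subset\cG$ such that
$$
\mu(\cG_1)\ge L^{-\eps},\qquad|E(x)\cap[L,2L]|\ge L^{2/3-3\eps}\quad\text{for }x\in\cG_1 .
$$

\emph{Step 2: the loop.} Choose $x\in\cG_1$ according to normalized $\mu$, then $S$ uniformly in $E(x)\cap[L,2L]$, and put $z=u_{-1/S}wx$. The pair $(x,S)$ has density at most $L^{-2/3+4\eps}$ with respect to $d\mu\,dS$. For fixed $S$ the map $x\mapsto z$ preserves $\mu$. Therefore
\begin{equation}\label{density}
\Prob(z\in Z)\le L^{1/3+4\eps}\mu(Z)\quad\text{for every Borel set }Z .
\end{equation}
Let $t=a+\log S$. For large $L$, both $z$ and, by \eqref{bruhat}, $g_tz=g_a\bar u_{-1/S}u_Sx$ lie in $\cB$. By \eqref{density}, $z$ almost surely has no horizontal or vertical saddle connection. So the coordinates of $z$ and $g_tz$ are related by a loop $M$ that starts and ends with $M_*$, and $\lambda(z)\in M\cdot\Delta$.

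The matrix $M$ expresses the identification of $H^1(g_tz,\R)$ with $H^1(z,\R)$ in these coordinates. On the real and imaginary parts of the differential it acts by the factors $e^t\asymp L$ and $e^{-t}$. On their symplectic complement it is bounded, because $\|u_S\|_x\le2$ and the other group elements involved are bounded. Thus $\|M\|\asymp L$ and $s_2(M)\lesssim1$. For large $L$ the initial and final copies of $M_*$ do not overlap, so all entries of $M$ are comparable. This proves (1). There are only finitely many loops of bounded norm.

\emph{Step 3: its distribution.} The volume of $M\cdot\Delta$ is $\asymp L^{-4}$, so (2) follows from \eqref{density}. By (1), $M$ differs from a matrix of rank one by a bounded matrix, so $M\cdot\Delta$ has diameter $\lesssim1/L$. Also $|\lambda(z)-\lambda(wx)|\lesssim1/L$. The event in (3) therefore places $\lambda(wx)$ in a tube of volume $\lesssim L^{-2}$. Since $wx$ has density at most $L^\eps$, this proves (3).
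\end{proof}

\subsection{The detours}
For a non-zero vector $h\ge0$ and $n\in\R^4$ put
$$
\varrho(h,n)=\dist(n,\R h)=\frac{|h\wedge n|}{|h|}.
$$
If $M$ satisfies Lemma \ref{neutral}(1), then $\|\wedge^2M\|\lesssim L$ and $|M^Th|\gtrsim L|h|$. Hence
\begin{equation}\label{loss}
\varrho(M^Th,M^Tn)\le C_1\,\varrho(h,n),
\end{equation}
with $C_1$ independent of $L$.

\begin{lem}\label{detour2}
There is a finite set $\cS$ of loops such that each pair $(h,n)$ satisfies $\varrho(S^Th,S^Tn)\le\varrho(h,n)/(2C_1)$ for some $S\in\cS$.
\end{lem}

\begin{proof}
We may rescale $h$ and $n$ and add a multiple of $h$ to $n$. By compactness it is then enough to show that $\inf_S\varrho(S^Th,S^Tn)=0$ for each fixed pair, where $S$ runs over all loops.

Write $\R^4=\R e_+\oplus\R e_-\oplus V$, where $e_+>0$ and $e_-$ are the expanded and contracted eigenvectors of $A^T$, and $A^T|_V$ is conjugate to an irrational rotation. By the Perron--Frobenius theorem, the $e_+$-component of $h$ is positive. So we may assume that $n\in\R e_-\oplus V$. If the $V$-component of $n$ is zero, then $(A^T)^kn\to0$ and we are done. Otherwise $(A^T)^kn$ accumulates on a whole ellipse in $V$ centered at $0$.

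The stable plane of $B^T$ meets $V\oplus\R e_+$ in a non-zero vector $n_*+ce_+$, with $n_*\in V$. A positive vector is not stable, so $n_*\ne0$, and we may scale it to lie on the ellipse. Along a subsequence of $k$, the vector $(A^T)^kn$ tends to $n_*$ and the direction of $(A^T)^kh$ tends to that of $e_+$. For $S=A^kB^m$ the quantity $\varrho(S^Th,S^Tn)$ then has a limit that is at most $|(B^T)^m(n_*+ce_+)|$. This tends to zero as $m\to\infty$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{theo iet}}
Fix a path $P_0$ from $\pi$ to $(4\,3\,2\,1)$. Let $M_1,M_2,\dots$ be independent copies of the loop of Lemma \ref{neutral}. Define inductively
$$
h_k=P_k^T(1,1,1,1)^T,\qquad n_k=P_k^T(1,0,0,0)^T,\qquad P_{k+1}=P_kS_kM_{k+1},
$$
where $S_k\in\cS$ is given by Lemma \ref{detour2} for the pair $(h_k,n_k)$. By \eqref{loss},
$$
\varrho(h_k,n_k)\lesssim2^{-k}.
$$
The infinite path contains $M_*$ infinitely often. So the simplices $P_k\cdot\Delta$ shrink to a single random point $\lambda$, and the exchange $T_\lambda$ is uniquely ergodic \cite{V82}. Let $\Delta_0=\bigcup_{S\in\cS}SM_*\cdot\Delta$. This is a compact subset of the interior of $\Delta$, independent of $L$, and $\lambda=P_k\cdot y_k$ with $y_k\in\Delta_0$.

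\begin{lem}
The exchange $T_\lambda$ has the eigenvalue $e^{2\pi i\lambda_1}\ne1$.
\end{lem}

\begin{proof}
Let $v$ be the constant $\lambda_1$ minus the indicator function of the first interval. Its sums along the returns of level $k$ form the vector $v_k=\lambda_1h_k-n_k$. Since $v$ has mean zero, $\langle v_k,y_k\rangle=0$. Write $v_k=ch_k+e$ with $|e|=\varrho(h_k,n_k)$. As $\langle h_k,y_k\rangle\gtrsim|h_k|$, we get $|ch_k|\lesssim|e|$, and so $|v_k|\lesssim2^{-k}$.

We use the usual decomposition of an orbit segment into returns of all levels, see \cite{MMY}. Apart from boundedly many single steps, the segment is a union of such returns, and the number of those of level $k$ is at most twice the largest column sum of $S_kM_{k+1}$. This number is bounded in $k$, so the Birkhoff sums of $v$ are uniformly bounded. The bounded function $U=-\limsup_m\sum_{i<m}v\circ T_\lambda^i$ satisfies $U\circ T_\lambda-U=v$. Hence $e^{2\pi iU}$ is the required eigenfunction.
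\end{proof}

\begin{lem}\label{frostman}
There are $c,C>0$, independent of $L$, such that for $j\ge1$ and every closed set $Z$ of diameter $r<c(CL)^{-2j}$,
$$
\Prob(\lambda\in Z)\le\big(CL^{-17/3+5\eps}\big)^j .
$$
\end{lem}

\begin{proof}
All constants below are independent of $L$. The matrix $Q_i=P_iS_i$ and the set $D_i=\{y\in\Delta:Q_i\cdot y\in Z\}$ depend only on $M_1,\dots,M_i$. If $\lambda\in Z$, then $M_{i+1}\cdot\Delta_0$ meets $D_i$ for every $i\ge0$. We bound the conditional probability of this event for $i<2j$.

By Lemma \ref{neutral}(1), both $\|Q_i\|$ and $\|\wedge^2Q_i\|$ are at most $C^{i+1}L^i$, and $\|Q_i\|\ge C^{-i-1}L^i$. Enlarging $C$ and using \eqref{sympl}, we get
$$
\|Q_i^{-1}\|\le C^{i+1}L^i,\qquad s_2(Q_i^{-1})\le C^{i+1}.
$$
Let $\Sigma$ denote the sum of coordinates. For $y,y'\in D_i$ and $e=Q_i\cdot y'-Q_i\cdot y$ we have $|e|\le r$ and
$$
y'-y=\Sigma(Q_iy')\big(Q_i^{-1}e-\Sigma(Q_i^{-1}e)\,y\big).
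$$
After enlarging $C$ again, it follows that $D_i$ has diameter at most $C^{i+1}L^{2i}r$ and lies within $C^{i+1}L^ir$ of a line.

If $j\le i<2j$, then $D_i$ lies within $1/L$ of a line. By Lemma \ref{neutral}(3), the conditional probability is at most $C_0L^{-2+\eps}$.

If $i<j$, then $D_i$ has diameter less than $cL^{-2}$. Every value $M$ of the random loop has $\|M\|\|M^{-1}\|\lesssim L^2$. So, for small $c$, the interior of $M\cdot\Delta$ contains the $cL^{-2}$-neighborhood of $M\cdot\Delta_0$. The simplices $M\cdot\Delta$ for which $M\cdot\Delta_0$ meets $D_i$ thus have a common interior point, and these loops are initial segments of one path. They all end with $M_*$ and have norm $\asymp L$. Each further disjoint copy of $M_*$ multiplies the sum of the entries by at least four, so the number of these loops is bounded. By Lemma \ref{neutral}(2), the conditional probability is $\lesssim L^{-11/3+4\eps}$.

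Multiplying the $2j$ bounds proves the lemma.
\end{proof}

By Lemma \ref{mass}, the possible values of $\lambda$ form a set of dimension at least
$$
\frac{(17/3-5\eps)\log L-\log C}{2\log L+2\log C}.
$$
Letting $L\to\infty$ and then $\eps\to0$ proves Theorem \ref{theo iet}. \qed

\section{Examples}\label{s7}

\subsection{Genus two}
The degree of the trace field is at most the genus \cite{KS}. So Theorem \ref{theo main} applies to every Veech surface $X$ of genus two with $K\ne\Q$. Bainbridge \cite{Ba} showed that $\chi=1/3$ in $\cH(2)$ and $\chi=1/2$ in $\cH(1,1)$. Together with Theorem \ref{AD theo}, this gives
$$
\HD(\NWM(X))=\delta\in
\begin{cases}[5/6,1)&\text{if }X\in\cH(2),\\ [3/4,1)&\text{if }X\in\cH(1,1).\end{cases}
$$

\subsection{Regular polygons}
The double pentagon and the regular octagon with opposite sides glued are such surfaces in $\cH(2)$. The regular decagon gives one in $\cH(1,1)$. The unfoldings of the three billiard tables are finite covers of these surfaces, unbranched away from the vertices \cite{V92}. Their Veech groups are therefore commensurable with those of the base surfaces, and they have the same critical exponents. This proves Corollary \ref{cor main}.

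For the pentagon, $\Gamma$ may be taken to be the Hecke group generated by
$$
\begin{pmatrix}0&-1\\1&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&\frac{1+\sqrt5}2\\0&1\end{pmatrix},
$$
and $\sigma$ changes the sign of $\sqrt5$. The dimension of the set of non-weakly mixing directions of this billiard is the abscissa of convergence of \eqref{series} for this group.

\begin{thebibliography}{99}

\bibitem{AAEKMU} H. Al-Saqban, P. Apisa, A. Erchenko, O. Khalil, S. Mirzadeh and C. Uyanik, \emph{Exceptional directions for the Teichm\"uller geodesic flow and Hausdorff dimension}, J. Eur. Math. Soc. 23 (2021).

\bibitem{AC} J. Athreya and J. Chaika, \emph{The Hausdorff dimension of non-uniquely ergodic directions in $\cH(2)$ is almost everywhere $1/2$}, Geom. Topol. 19 (2015).

\bibitem{AD} A. Avila and V. Delecroix, \emph{Weak mixing directions in non-arithmetic Veech surfaces}, J. Amer. Math. Soc. 29 (2016).

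\bibitem{AF} A. Avila and G. Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. 165 (2007).

\bibitem{AL} A. Avila and M. Leguil, \emph{Weak mixing properties of interval exchange transformations and translation flows}, Bull. Soc. Math. France 146 (2018).

\bibitem{Ba} M. Bainbridge, \emph{Euler characteristics of Teichm\"uller curves in genus two}, Geom. Topol. 11 (2007).

\bibitem{BN} M. Boshernitzan and A. Nogueira, \emph{Generalized eigenfunctions of interval exchange maps}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem{CM} J. Chaika and H. Masur, \emph{The set of non-uniquely ergodic $d$-IETs has Hausdorff codimension $1/2$}, Invent. Math. 222 (2020); arXiv:1801.00770.

\bibitem{EM} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).

\bibitem{Fo} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

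\bibitem{KS} R. Kenyon and J. Smillie, \emph{Billiards on rational-angled triangles}, Comment. Math. Helv. 75 (2000).

\bibitem{Ke} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959).

\bibitem{MMY} S. Marmi, P. Moussa and J.-C. Yoccoz, \emph{The cohomological equation for Roth-type interval exchange maps}, J. Amer. Math. Soc. 18 (2005).

\bibitem{Ma} H. Masur, \emph{Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}, Duke Math. J. 66 (1992).

\bibitem{MU} V. Mayer and M. Urba\'nski, \emph{The exact value of Hausdorff dimension of escaping sets of class $\cB$ meromorphic functions}, Geom. Funct. Anal. 32 (2022); arXiv:2103.02254.

\bibitem{RU} L. Rempe-Gillen and M. Urba\'nski, \emph{Non-autonomous conformal iterated function systems and Moran-set constructions}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem{V82} W. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).

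\bibitem{V84} W. Veech, \emph{The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. 106 (1984).

\bibitem{V89} W. Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. 97 (1989).

\bibitem{V92} W. Veech, \emph{The billiard in a regular polygon}, Geom. Funct. Anal. 2 (1992).

\bibitem{Wei} Y. Wei, \emph{Hausdorff dimension of nonergodic directions in higher genus via effective equidistribution}, arXiv:2611.07833.

\bibitem{Yo} J.-C. Yoccoz, \emph{Interval exchange maps and translation surfaces}, in: Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc. 10 (2010).

\end{thebibliography}

\end{document}
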